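# Free Products of NIP Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sela proved that the free product of two stable groups is stable. We prove that the free product of two NIP groups is NIP, with no further assumption on the factors, which may carry additional structure. More generally, the fundamental group of a finite acylindrical graph of groups is NIP, or stable, exactly when the graph of groups has this property as a first order structure. The proofs rest on a geometric criterion for a subgroup of a nonstandard model to be elementary. They use the structure of actions on real trees, and do not use the sieve procedure.

&nbsp;

Sela proved that free groups are stable [Se2], and in [Se3] he carried his analysis over to free products. He showed that the theory of $A*B$ depends only on the theories of the factors ([Se3], theorem 7.1), and that $A*B$ is stable if $A$ and $B$ are ([Se3], theorem 8.1).

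Many familiar groups, such as $SL_n(\mathbb R)$ and $SL_n(\mathbb Q_p)$, are unstable but NIP: no definable family of sets shatters arbitrarily large finite sets (see [Si]). The argument of [Se3] traces an instance of the order property back to the factors, so it gives no information about such groups. We know of no earlier preservation theorem that covers them.

**Theorem 6.1.** *Let $A$ and $B$ be NIP groups. Then $A*B$ is NIP.*

We work in a more general setting. A finite graph of groups is viewed as a structure $\mathbb A$. Its sorts are the vertex groups. Its relations are the multiplications, the graphs of the edge isomorphisms, and any countable family of further relations. The group $\pi_1(\mathbb A)$, taken with respect to a maximal tree, is equipped with all these relations and with predicates for the vertex groups and the stable letters.

Following [Se1], $\mathbb A$ is *acylindrical* if, for some $\kappa$, only the identity fixes a path of length $\kappa$ in the Bass–Serre tree. Edge groups may be infinite. Free products are acylindrical, and so are amalgams over a subgroup that is malnormal in one factor.

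**Theorem 6.2.** *Let $\mathbb A$ be a finite acylindrical graph of groups. Then $\pi_1(\mathbb A)$ is NIP if and only if $\mathbb A$ is NIP, and it is stable if and only if $\mathbb A$ is stable.*

**Theorem 5.6.** *If $\mathbb A$ is a finite acylindrical graph of groups and $\mathbb A'\equiv\mathbb A$, then $\pi_1(\mathbb A')\equiv\pi_1(\mathbb A)$.*

No result of [Se2] or [Se3] is used, so these statements also reprove the theorems quoted above. We do not settle whether simplicity or NTP$_2$ is preserved. The "only if" in theorem 6.2 uses the predicates for the vertex groups.

In section 1 we pass to a nonstandard model, where lengths fall into levels and each level has its own real tree. The subgroups below a given level are analogues of the hulls studied by Debruille [De], who attributes them to Ould Houcine. In section 2 we define closed subgroups and prove a combination theorem for them. Sections 3 and 4 show that Diophantine conditions can be solved inside a closed subgroup. The descent through the levels is made finite by Dunwoody's bound on tracks, in the spirit of [De-Po].

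In section 5 we prove that a closed subgroup that admits nonstandard powers, as in Lyndon's completion [Ly], is elementary. The generic words and Dehn twists in the proof descend from Merzlyakov's words [Me] and Sela's test sequences. Section 6 applies this to indiscernible sequences.

## §1. Limit Trees

Fix a finite acylindrical graph of groups. If its fundamental group fixes a vertex, it is a vertex group. If it preserves a line and fixes no vertex, it is $\mathbb Z$ or $D_\infty$, and the vertex groups have order at most 2. In these cases it is interpretable in the graph of groups or in $(\mathbb Z,+)$, and our theorems are clear. We exclude them. There are then infinitely many orbits of axes of hyperbolic elements [Be-Fu].

Let $\mathfrak M$ be a special elementary extension, of large cofinality, of a well-ordered rank initial segment of the set-theoretic universe that contains the graph of groups. From now on $\mathbb A$, $G$, $T$ and ${}^*\mathbb Z$ denote the graph of groups, its fundamental group, its tree and the integers, as interpreted in $\mathfrak M$.

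A set is *internal* if it is definable in $\mathfrak M$, and *small* if it has at most continuum many elements. Every subset of $\mathfrak M$ generates an elementary submodel. Small types are realized, and small partial elementary maps of $\mathfrak M$, of $\mathbb A$ or of $({}^*\mathbb Z,+,1)$ extend to automorphisms ([Hod], chapter 10). A *limit* of a family of tuples is a realization of a small type that is finitely satisfied in the family. We may add to this type any small set of internal conditions that hold throughout the family.

Write $a\lesssim b$ if $a\le n(b+1)$ for a standard $n$, and $a\ll b$ if $b\lesssim a$ fails. The classes of this preorder on ${}^*\mathbb N$ are the *levels*. The least one is the *finite* level. A *cut* is a non-empty initial segment of levels.

Fix a vertex $o$ and put $|g|=d(o,go)$. The level of $g$ is that of $|g|$, and $\ell(g)$ is its translation length. For $H\le G$, the subgroups $H_I$, $H_{\le\lambda}$ and $H_{<\lambda}$ consist of the elements whose levels lie in the indicated cut. The subgroup $G_{\rm fin}$ of elements of finite level is the ordinary fundamental group of $\mathbb A$.

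Two hyperbolic elements whose axes share a path longer than $\ell(g)+\ell(h)+\kappa$ commute. The stabilizer $E(g)$ of an axis acts faithfully on it, and we call it a *line group*. Its translations form the centralizer of $g$. They are the powers $u^n$, $n\in{}^*\mathbb Z$, of a *generator* $u$. Its other elements, if any, are *flips*.

When an infinite level $\lambda$ is fixed, we write
$$\Gamma=G_{\le\lambda},\qquad P=G_{<\lambda},\qquad \|g\|=\operatorname{st}(|g|/\lambda).$$
Then $X=\Gamma/P$, with the metric $\|g^{-1}h\|$, is a real tree. It is the asymptotic cone of $T$, and $\Gamma$ acts transitively on it. Its base point $o$ has stabilizer $P$. Arcs are non-degenerate, and two sets *overlap* if they share an arc. The *segment* of $g$ is $[o,go]$. A product is *without cancellation* if its norm is the sum of the norms of its factors.

A *periodic line* is the image in $X$ of the axis of a hyperbolic $u\in\Gamma$ with $\ell(u)\ll\lambda$. By acylindricity, a non-trivial element that fixes an arc is such a $u$, and the arc lies on its line. Overlapping periodic lines come from the same axis. A line along which $\Gamma$ has arbitrarily short translations is periodic, since these translations commute.

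Let $u\in P$ be hyperbolic. The powers $u^n\in\Gamma$ with $n$ divisible by every standard integer form a $\mathbb Q$-space, which maps onto the translations of the line. Hence it has a subspace $V(u)\cong\mathbb R$ such that
$$E(u)\cap\Gamma=V(u)\rtimes(E(u)\cap P).$$

A subgroup $P\le H\le\Gamma$ is *convex* if $Ho$ is a subtree. Distinct translates of $Ho$ are then disjoint.

**Lemma 1.1.** *Let $P\subset\mathcal S\subset\Gamma$ be symmetric. Suppose that $a,b\in\mathcal S$ whenever $ab\in\mathcal S$ is a product without cancellation. Then $\langle\mathcal S\rangle$ is convex, and its elements are products without cancellation of elements of $\mathcal S$. A map from $\mathcal S$ to a group that respects inverses and these factorizations extends to a homomorphism.*

*Proof:* Two such products with the same value subdivide the same segment, so they have a common refinement. Thus the extension is well defined on these products. For two of them, $g$ and $h$, the center of the tripod gives factorizations without cancellation $g=ac$, $h=c^{-1}b$ and $gh=ab$. So they form a group, and the extension is multiplicative. □

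The convex subgroup *generated* by a family of subtrees is obtained by taking for $\mathcal S$ the group $P$ and all elements whose segments lie in translates of these subtrees. It is *lean* if it is generated by a small family of arcs. Put
$$\delta(x,y)=\min\{|p|+|q| : pxq=y\},\qquad \delta_\lambda=\operatorname{st}(\delta/\lambda).$$
Note that $\delta_\lambda(x,1)=\|x\|$. If $x,y$ lie in a convex $H$, then $\delta_\lambda(x,y)$ is attained with $p,q\in H$. Indeed, $p\in H$ if $p[o,xo]$ meets $[o,yo]$, and otherwise the pair $(x^{-1},y)$ is no worse.

A *surface subgroup* of $\Gamma$ is the group of a compact hyperbolic 2-orbifold with cone points, acting on a subtree of $X$ as on the dual tree of an arational measured foliation. This subtree is a *surface tree*. It is *indecomposable* [Gu]: each of its arcs is covered by finitely many translates of any other arc, consecutive ones overlapping. A *piece* is a surface tree or a periodic line. If $H$ is convex and $Ho$ overlaps a piece, then $Ho$ contains the piece and $H$ contains its stabilizer.

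We use the following form of Rips' theory. Mirrors do not occur in it, because a reflection would fix an arc.

**Theorem 1.2** ([Gu], theorem 5.1). *Let a finitely generated group act minimally and non-trivially on a real tree with trivial arc stabilizers. Suppose that it does not split freely relative to a given finite family of subgroups that fix points. Then the tree is covered by an invariant family of pairwise non-overlapping subtrees, each arc by finitely many of them. Under its stabilizer, each of them is a line with dense orbits, or is dual to an arational foliation on a 2-orbifold.*

The next statement is close to Reynolds' finite index theorem [Re].

**Proposition 1.3.** *Distinct pieces do not overlap. The stabilizer of a surface tree is a surface subgroup.*

*Proof:* A surface tree that overlapped a periodic line would lie in it, by indecomposability. So its arcs have trivial stabilizers. Let the trees $Y_1,Y_2$ of surface subgroups $S_1,S_2$ share an arc $J$.

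We claim that $S_1,S_2$ do not generate their free product. Cover $J$ by finitely many $S_i$-translates of each of three disjoint subarcs. This gives a finite set $\Phi_i\subset S_i\setminus\{1\}$ such that every point of $J$ is carried into $J$ by at least two of its elements. In a free product, a point of $J$ with trivial stabilizer in $\langle S_1,S_2\rangle$ would reach $2^n$ points of $J$ in $n$ alternating steps. But the steps are restrictions of finitely many isometries of $\mathbb R$, and these generate a group of polynomial growth.

Let $L$ be generated by $S_1$, $S_2$, and possibly an element that conjugates $S_1$ to $S_2$. In a free splitting of $L$ relative to the boundary subgroups, each $S_i$ fixes a unique vertex. By the claim the two vertices coincide, so the splitting is trivial. The $L$-translates of $Y_1$ and $Y_2$ form an indecomposable tree with trivial arc stabilizers. By theorem 1.2, $L$ is a surface subgroup.

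The boundary subgroups of $S_i$ fix points, so they are peripheral in $L$. A non-cyclic finitely generated subgroup of infinite index in $L$ splits freely relative to its peripheral subgroups. Hence $S_i$ has finite index, and $Y_1=Y_2$ is the tree of $L$.

Finally, take $S_2=gS_1g^{-1}$, where $g$ preserves $Y_1$. We see that every finitely generated overgroup of $S_1$ in the stabilizer is a surface subgroup. The index of $S_1$ in it is bounded by the Euler characteristic, so the stabilizer is one of these groups. □

Let $H$ be convex, and let $Y\ni o$ be a piece that overlaps no translate of $Ho$. Let $S$ be its stabilizer, let $\tilde Y=\{a:ao\in Y\}$, and let $H^+$ be the convex subgroup generated by $Ho$ and $Y$. Suppose that $h:S\to G$ is a homomorphism and that $f:\tilde Y\to G$ satisfies
$$f(\sigma ap)=h(\sigma)f(a)p\qquad(\sigma\in S,\ p\in P).$$
By lemma 1.1, the rule $a^{-1}b\mapsto f(a)^{-1}f(b)$ defines a homomorphism on $H^+$ that fixes $H$. The map $f$ can be prescribed on representatives $a$ of the $S$-orbits in $Y$, subject only to $h(\sigma)f(a)=f(a)a^{-1}\sigma a$ for the $\sigma$ that fix $ao$.

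**Lemma 1.4.** *Any finite subset of $\tilde Y$ can be given arbitrarily small norms by an automorphism of $H^+$ that fixes $H$.*

*Proof:* For a periodic line, let $h$ fix $S\cap P$ and divide $V(u)$ by a large integer, and put $f(1)=1$.

For a surface we use the shortening theorem ([Ri-Se]; see [We-Re] for orbifolds). For every finite $B\subset S$ there is an automorphism $h$, inner on each point stabilizer, such that $h(B)$ moves $o$ arbitrarily little. If $h$ is conjugation by $c$ on the stabilizer of $ao$, put $f(a)=ca$. If $B$ contains a non-trivial element of this stabilizer, then $f(a)o$ is close to $o$. If the stabilizer is trivial, then $c$ is arbitrary, and we choose it so that $f(a)o$ is close to $o$. It remains to include in $B$ the elements that express the given finite set, and $1$, through the orbit representatives. □

## §2. Closed Subgroups

A formula in the language of $G$ is *positive* if it is built from equations and relation symbols by $\wedge$, $\vee$ and $\exists$. Being elliptic is positive, and so is $|x|\le r$ for standard $r$. All relation symbols are supported in $G_{\rm fin}$, so homomorphisms that fix $G_{\rm fin}$ preserve positive formulas. A finite set $F$ is *centered* if the level of $\max_{f\in F}|f|$ is least among its conjugates.

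**Definition 2.1.** A subgroup $H\ge G_{\rm fin}$ is *closed* if, for every infinite level $\lambda$:

- (C1) $H_{\le\lambda}o$ is a subtree of $X$;
- (C2) $H$ contains every $g\in\Gamma$ such that this subtree overlaps its $g$-translate;
- (C3) every element of $H$ is conjugate in $H$ to a centered one.

It is *full* if, in addition, $E(g)\le H$ for every hyperbolic $g\in H$. A subgroup $N$ is a *skeleton* if it satisfies (C1) and:

- (S1) if $x,y\in N_{\le\lambda}$ and $\delta_\lambda(x,y)=0$, then $pxq=y$ for some $p,q\in N_{<\lambda}$;
- (S2) every finite subset of $N$ is conjugate in $N$ to a centered one;
- (S3) $N$ contains a generator of $E(g)$ for every hyperbolic $g\in N$;
- (S4) for every cut $I$, a positive formula over $N_I$ that holds in $G$ has witnesses in $N_I$.

We call these groups $E(g)$ the line groups of $N$.

**Lemma 2.2.** *A closed subgroup $H$ satisfies (S1)–(S3), and every $H_I$ is closed. Convex subgroups are closed.*

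*Proof:* (S1) follows from (C2). So does (S3), after centering $g$.

For (S2), let $F$ be finite, and center a non-trivial $g\in F$. Let $v$ be the vertex nearest to $o$ among those of least displacement under $F$, and let $\mu$ be the level of this displacement. If $\lambda=d(o,v)\gg\mu$, then $v$ lies on the segment of some element of $F$, and $g$ fixes the arc $[o,v]$ of $X$. This arc is therefore periodic, and (C2) gives $E(g)\cap\Gamma\le H$. An element of this group carries $o$ to distance $\lesssim\mu$ from $v$, and so centers $F$.

Suppose that $a\in H$ centers a non-trivial $g\in H_I$, and $a\notin G_I$. Then the segment of $a$ is periodic along the axis of $g$. By (C2) we can multiply $a$ by a translation along this axis to bring it into $H_I$. So $H_I$ is closed.

In a convex subgroup, an element that is not centered fixes the midpoint of its segment. It can thus be conjugated into $P$, and then centered by $P$. □

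**Lemma 2.3.** *If $H$ is closed and $I$ is a cut, then $\langle H,G_I\rangle=H*_{H_I}G_I$, and this group is closed.*

*Proof:* Take a reduced word that has a syllable in $H\setminus H_I$, and work at the highest level $\lambda$ of its syllables. We prove two claims by induction on the length.

(a) There is no cancellation between consecutive syllables of level $\lambda$.

(b) If the word begins and ends in $G_I\setminus H$, its value is not in $H$.

Cancellation across a subword $p$ puts $p$ in $H$ by (C2), contrary to (b) for a shorter word. If (b) failed, then by (a) the first syllable of level $\lambda$ would overlap an element of $H$. The subword before it would then lie in $H$.

Claim (a) gives the amalgam, (C1) and (C2). Applied to cyclically reduced words it gives (C3). □

We now combine one or two skeleta with their line groups. Let $N_0\le N_1,N_2$ be skeleta. From each conjugacy class of line groups of $N_1$ or $N_2$ choose a member $K$ whose generator, together with a flip if there is one, is centered. Choose these elements in $N_0$ if possible, and otherwise in the skeleton concerned. We call $K$ a *leaf*, *attached* to those $N_i$ that contain its generator $u$. For these, $K_{\le|u|}\le N_i$. The group $G_{\rm fin}$ is also a leaf, attached to both skeleta.

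**Definition 2.4.** $N_1$ and $N_2$ are *independent* over $N_0$ if $N_i=G\cap M_i$ for elementary submodels $M_0\subset M_1,M_2$ of $\mathfrak M$, and:

- (I1) for all finite tuples $a$ in $M_1$ and $b$ in $M_2$, there is a *copy* $b'$ in $M_0$ with the same type over $a$ as $b$;
- (I2) let $x\in N_2$, and let $A$ be $1$, $N_0$, or $K\cap N_2$ for a line leaf $K$ attached to $N_2$. Then $AxN_0$ has an element of least level, unless $A=N_0$ and $x\in N_0K'N_0$ for a line leaf $K'$ attached to $N_0$.

When $A=K\cap N_2$, levels up to that of the generator of $K$ are regarded as equal. Note that (I1) gives $N_1\cap N_2=N_0$.

**Theorem 2.5.** *Let $N_1$ be a skeleton, or let $N_1,N_2$ be independent over $N_0$. The group $H$ generated by the skeleta and the leaves is closed. It is their free product, with the two copies of $N_0$ identified, and the two copies of $Z\cap N_i$ identified for each leaf $Z$ attached to $N_i$. Every $g\in H$ is a product of elements of these groups of level at most that of $g$. Every periodic arc of $H$ lies on an $H$-translate of the line of a leaf.*

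*Proof:* Let $Q$ be the abstract group described. For a single skeleton, ignore all references to $N_2$.

*Overlaps.* Suppose that the tree of a skeleton overlaps a periodic line. Applying (S1) to shifted subarcs, we see that the skeleton contains translations of every real length along the line. By (S4), the line group is conjugate in the skeleton to a leaf. By (I1), an arc or a line group that occurs in both $N_1$ and $N_2$, up to translation, occurs in $N_0$.

Now let $x\in Z$ and $y\in Z'$ have level $\lambda$, where $Z,Z'$ are skeleta or leaves. If $p\in P$ and $xpy$ has cancellation, then
$$p\in Z\,C\,Z'. \tag{1}$$
Here $C=1$ if the cancelled arc is not periodic. Otherwise $C$ is the translation group of the corresponding leaf. That leaf is attached to those of $Z,Z'$ that are skeleta, and equal to those that are leaves.

*Words.* A word is a linear or cyclic sequence of *syllables* from $N_1$ or $N_2$, separated by *links*. A link is an element of a leaf attached to both adjacent skeleta, or it is blank and the two skeleta differ. We order words by the number $n$ of syllables, and then by the number of non-blank links.

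Take a least word representing a given element or conjugacy class. No link $k\in Z$ between $N_i$ and $N_j$ lies in $(Z\cap N_i)(Z\cap N_j)$, since it could then be absorbed. In particular, a link in a line leaf has a higher level than the generator. If all syllables and links have finite level, the word therefore lies in the leaf $G_{\rm fin}$ of $Q$. We assume this is not so.

*Normalization.* To each side of a syllable $x\in N_i$ assign a group. It is $K\cap N_i$ next to a link in a line leaf $K$. It is $N_0$ next to a blank link if $i=2$. It is trivial otherwise. Replace $x$ by an element of least level in the resulting double coset, ignoring levels up to those of the generators involved. Compensate in the adjacent links or $N_1$-syllables, and treat the $N_2$-syllables first.

If one side is $N_0$, such an element exists by (I2), since in the exceptional case $x$ could be replaced by a link. If the sides have generators $u$ and $u'$, center $\{u,xu'x^{-1}\}$ by $a\in N_i$, at level $\mu$. By (S4) there are $a_1,a_2\in N_i$ of level at most $\mu$ with $a\in E(u)a_1$ and $x^{-1}a\in E(u')a_2$. Then $a_1a_2^{-1}$ is the required element. If only one side is non-trivial, apply (S4) to the conjugacy of $u$ and $x^{-1}ux$.

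*Sliding.* Work at the highest level $\lambda$ of the syllables and links, and call those of level $\lambda$ *long*. We remove all cancellation between long terms that have no syllable between them. There are three cases.

(i) A syllable cancels against an adjacent link. The cancelled part is a translation in $K\cap N_i$, and we move it into the link.

(ii) Two syllables cancel across a blank link. By (I1), the cancelled part is represented by an element of $N_0$, which we move across.

(iii) Syllables $x\in N_i$ and $y\in N_j$ cancel across a short link $k\in Z$. By (1), $k\in p_1Cp_2$ with $p_1\in N_i$ and $p_2\in N_j$. We claim that $Z\cap p_1Cp_2$ contains some $k_0\in(Z\cap N_i)(Z\cap N_j)$.

For $i=j$ this is (S4). For $(i,j)=(1,2)$, take a copy $p_2'$ of $p_2$ over $p_1$ and the generators concerned. There is $k_1\in N_1\cap Z\cap p_1Cp_2'$. The set $Z\cap p_2'^{-1}Cp_2$ contains $k_1^{-1}k$, so it contains some $k_2\in N_2$. Take $k_0=k_1k_2$. When $Z=G_{\rm fin}$, replace $Z$ here by a ball of standard radius. The case $(2,1)$ is symmetric.

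By minimality, $k_0^{-1}k$ is an element of $Z\cap p_2^{-1}Cp_2$ outside $N_j$. Translations of finite level along a line of $N_j$ lie in $N_j$, so $Z\ne G_{\rm fin}$. Hence $Z$ is the line group of the cancelled arc. We move the cancelled parts of $x$ and $y$ into the link.

Each move only trims long terms, so the process ends. Some term remains long. Indeed, a long $N_2$-syllable stays in its double coset. If there is none, move (ii) does not occur, and the same holds for the long $N_1$-syllables. If no syllable is long, nothing is moved.

*Conclusion.* Any remaining cancellation is across a subword $p$ that contains a syllable. Rewriting $p$ by (1) lowers $n$.

Suppose that $Q\to G$ has a kernel, and take a least cyclic word in it. Its long terms form a closed path in $X$, which backtracks in at least two places. Read (1) at one of them as a cyclic word. It has fewer than $n$ syllables, since it omits the syllables at the other place. So (1) holds in $Q$, and we get a smaller word in the kernel. This contradiction gives $Q=H$.

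Hence least linear words have no cancellation after sliding. This proves (C1) and the last two assertions, and (1) gives (C2). A least cyclic word either lies in one skeleton or leaf, where it can be centered, or has no cyclic cancellation and is centered already. This proves (C3). □

## §3. Lifting Solutions at One Level

Fix an infinite level $\lambda$. For a convex $H$, let $R_H$ be the convex subgroup generated by $Ho$ and all the pieces. We show that solutions of equations are almost isometric specializations of solutions in a free extension of $R_H$.

We use Horbez's theorem ([Hor], theorem 5.3). Let a countable group $L_1*\dots*L_k*F_m$ act minimally and non-trivially on a real tree, with trivial arc stabilizers and with each $L_i$ fixing a point. Then its length function is a limit of length functions of Grushko trees for this decomposition that admit equivariant 1-Lipschitz maps to the given tree.

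**Lemma 3.1.** *Let $\bar x$ in $\Gamma$ solve a finite system of equations over $R_H$, and let $\eta>0$. There are $t_1,\dots,t_n\in\Gamma\setminus P$ and a solution $\tilde x$ in $R_H*F(\tau_1,\dots,\tau_n)$ that specializes to $\bar x$ under $\tau_j\mapsto t_j$. Each $\tilde x_i$ is a word of weight less than $\|x_i\|+\eta$, where $\tau_j$ has weight $\|t_j\|$ and coefficients have their norms as weights.*

*Proof:* Adding variables, we may assume that the equations have the forms $x_ix_jx_k=1$ and $x_i=h$. Variables with values in $P$ are treated as coefficients.

Let $J$ be the disjoint union of the segments. For $s\in J$ choose $z_s$ with $z_so=s$, taking $1$ and $x_i$ at the ends. For $s,t$ in one segment, put $z_{st}=z_s^{-1}z_t$. After cutting at the centers of the tripods, the equations follow from finitely many relations
$$p\,z_{st}\,q=z_{s't'}\quad(p,q\in P),\qquad\qquad z_{st}=h\in R_H.$$
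The former define partial isometries of $J$. Add the identity maps of all the intervals that occur.

By Imanishi's theorem ([GLP], theorem 3.1), the complement of a finite set in $J$ is a finite union of invariant components, each a finite union of open intervals. In a component, either every orbit is dense, or, after cutting at midpoints, every orbit meets each interval once and no domain ends inside an interval. Cut the relations at the finite set, and treat each component separately.

If all the intervals of a component lie in translates of $R_Ho$, keep their factors as coefficients.

Otherwise, suppose first that the orbits are finite. All the intervals are translates of the segment of one element $t\notin R_H$, which has trivial stabilizer. Each factor is uniquely $pt^{\pm1}q$, and we lift it to $p\tau^{\pm1}q$.

Now suppose that the orbits are dense. The germ at an endpoint of an interval has an infinite orbit, since otherwise nearby orbits would be finite. So it is carried to a germ at an interior point. Each closed interval is therefore covered by finitely many translates of any arc of the component. It follows that the component overlaps no translate of $R_Ho$, and in particular no piece.

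Let $P_0\le P$ be non-trivial and finitely generated, and let it contain the coefficients. Let $L$ be generated by $P_0$ and the factors. The convex hull of $Lo$ overlaps no piece, so it has trivial arc stabilizers, and it is minimal. By theorem 1.2, each factor of the Grushko decomposition of $L$ relative to $P_0$ fixes a point.

Horbez's theorem gives a Grushko tree with a 1-Lipschitz map $f$ to $X$. The vertex $v_0$ fixed by $P_0$ maps to $o$. For $1\ne p\in P_0$, the translation length of $p\cdot xpx^{-1}$ in either tree is twice the displacement of the base point by $x$. So we can make $d(v_0,xv_0)$ arbitrarily close to $\|x\|$ for our finitely many factors $x$.

For each vertex $v$ of a fundamental domain choose $\gamma_v$ with $\gamma_vo=f(v)$, taking $\gamma_{v_0}=1$. To an edge from $v$ to $gw$ assign $t=\gamma_v^{-1}g\gamma_w$, whose norm is at most the length of the edge. Send the group of $v$ into $P$ by conjugation by $\gamma_v$. Send the edge to a new letter $\tau$, or to $t$ if $t\in P$. This lifts $L$ to $P*F(\bar\tau)$, fixes $P_0$, and gives the required weights. □

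**Lemma 3.2.** *Let $H$ be lean, and let $l_1,\dots,l_n>0$. There is a limit $(t'_1,\dots,t'_n)$ of tuples from $R_H$, with $\|t'_j\|=l_j$, such that no translate of the segment of $t'_j$ overlaps $R_Ho$ or the segment of another $t'_k$, and no non-trivial translate overlaps the segment itself.*

*Proof:* Fix $m$. Approximate each $t'_j$ by a product of $m$ translations of norm $l_j/m$ along axes of standard elements, all in different orbits. These products have no cancellation.

A self-overlap longer than $3l_j/m$ carries two consecutive factors onto themselves, so it is trivial. An overlap with a given arc that is longer than $2l_j/m$ contains a whole factor. Only finitely many periodic lines meet a given arc in length $l_j/m$ or more, and we avoid their orbits.

Pass to a limit, using the generating arcs of $H$. The resulting segments overlap no piece, because every arc of a piece has non-trivial self-overlaps. □

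## §4. Diophantine Conditions

A *Diophantine condition* is a finite conjunction of positive formulas and negations of positive formulas.

**Theorem 4.1.** *Let $D$ be closed. A Diophantine condition over $D$ that has a solution in $G$ has a solution in $D$.*

Witnesses for the positive formulas may be taken as additional variables. Those that occur in relation symbols lie in $G_{\rm fin}$, and may be taken as coefficients. So the positive part is a system of equations. We prove the theorem first without negated formulas, and then in general. In both cases it follows from the corresponding case of the next lemma.

**Lemma 4.2.** *Let $D$ be closed and let $\mu$ be a level. Let $\theta$ be a satisfiable conjunction of equations over $D_{\le\mu}$ and negated positive formulas over $D$. Then $\theta$ has a solution in $\langle D_{\le\mu},G_{<\mu}\rangle$, or in $G_{\rm fin}$ if $\mu$ is finite.*

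*Proof of theorem 4.1 from lemma 4.2:* Write the equations as $x_1d_1x_2d_2x_3d_3=1$, where the $x_i$ are variables or their inverses and $d_i\in D$. Form a 2-complex with one edge for each variable and one triangle for each equation, and remove an open neighborhood of its vertex. The link of the vertex is a union of tracks, whose arcs are labelled by the coefficients.

At each stage we have disjoint tracks, including those of the link, and some complementary regions are declared *free*. The edges of the subdivided complex are labelled by elements of $G$, with trivial product around every face. The labels on the tracks and outside the free regions lie in $D$. A solution of the condition is read off from the labels by words over $D$. Initially every region is free.

The holonomy of a track is a finitely generated subgroup of $D$. By (S2), we can change the labels by a coboundary with values in $D$, so that the labels along each track have at most the level at which its holonomy is centered. Let $\mu$ be the highest of these levels among the tracks that bound free regions. The faces in the free regions are equations over $D_{\le\mu}$. Apply lemma 4.2 to them, together with the negated formulas. If $\mu$ is finite, all labels are now in $D$ and we are done.

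Otherwise the labels in the free regions lie in $D_{\le\mu}*_{D_{<\mu}}G_{<\mu}$, by lemma 2.3. Map the universal covers of the free regions equivariantly to the Bass–Serre tree of this amalgam. Send the bounding tracks to vertices of type $D$, edges to geodesics, and faces to tripods. The preimages of midpoints of edges are new tracks, disjoint from the old ones. The labels can be refined to lie in $D_{<\mu}$ on the new tracks, in $D$ on the regions of type $D$, and in $G_{<\mu}$ on the other regions. Only the latter remain free. If none remains we are done, and otherwise the next value of $\mu$ is lower.

Thus $r$ stages produce $r$ disjoint tracks whose holonomies are centered at different levels. Parallel tracks have conjugate holonomies. A finite 2-complex carries only boundedly many disjoint non-parallel tracks ([Du], theorem 2.2), so the process stops. □

*Proof of lemma 4.2 for equations:* Take a solution of least length. Let $\lambda$ be the larger of its level and $\mu$. We may assume that $\lambda$ is infinite. The group $H=\langle P,D_{\le\mu}\rangle$ is convex.

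Lemma 3.1, followed by $\tau_j\mapsto1$, gives a solution in $R_H$. It is a tuple of words in $H$ and in elements of $\tilde Y$, for finitely many pieces $Y$ that overlap no translate of $Ho$. Lemma 1.4 makes the latter elements arbitrarily short and preserves the equations. In a limit they lie in $P$, so there is a solution in $H$. If $\lambda\gg\mu$, then $H=P$, contrary to minimality. □

Positive formulas are now absolute for closed subgroups. Three consequences will be used without further comment.

- Closed subgroups are skeleta, by lemma 2.2.
- Every small subset of a closed subgroup lies in a small skeleton inside it, obtained by repeatedly adding the elements that the definition requires.
- Call an elementary submodel $M$ *admissible* if it contains a rational infinitely close to each real number. Then $G\cap M$ is a skeleton. Admissibility gives (C1), and for the other axioms one takes witnesses of least length.

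**Lemma 4.3.** *Let $N$ be a small skeleton and $\mu$ a level. For every positive formula $\phi(\bar x)$ over $N$ there is a positive formula $\phi'(\bar x)$ over $N_{\le\mu}$ that implies $\phi$ and is equivalent to it on $G_{\le\mu}$.*

*Proof:* Choose $\nu\gg\mu$ such that $N_{\le\nu}=N_{\le\mu}$, and let $I$ be the cut of $\nu$. We show that every solution $\bar b$ of $\phi$ in $G_I$ satisfies some $\phi'$ over $N_I$ that implies $\phi$. By saturation, finitely many such formulas then cover the solutions of length at most $\nu$.

Let $H$ be the group that theorem 2.5 associates with $N$. The formula $\phi(\bar b)$ has witnesses in the closed group $H*_{H_I}G_I$. By theorem 2.5, $H_I$ is generated by $N_I$, $G_{\rm fin}$ and the groups $K_I$. So the equations in $\phi$ follow from finitely many entries of the multiplication tables of $N$, $G_I$ and the line leaves $K$.

Let $A$ be the translation group of such a leaf, with generator $u$, and put $A_N=A\cap N$. Both $A_N$ and $A_NA_I$ are pure in $A$, because $A_N$ is pure and contains $u$. Hence the translations that occur generate, over $A_N$, a group $A_N\times\mathbb Z^r\times\mathbb Z^s$. Here $\mathbb Z^r$ has a basis in $A_I$, and every element of the group that lies in $A_I$ belongs to $(A_N)_I\times\mathbb Z^r$.

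Let $\phi'$ assert the existence of substitutes for these bases and for the elements of $G_I$ that occur, with $\bar x$ in place of $\bar b$ and with the elements of $N_I$ fixed. It requires the table entries and relation symbols used, the expressions through the bases, and the commutation of each basis element with $u$.

Given such substitutes, fix $N$ and send each $\mathbb Z^s$ to $1$. All the relations used are preserved, so we obtain witnesses for $\phi$. □

A *neighborhood* of a finite tuple $\bar x$ over a set of parameters is a set of tuples $\bar x'$ defined by conditions that hold for $\bar x$. These are a Diophantine condition over the parameters, and finitely many *metric conditions*
$$\|x_i'\|<r,\qquad \delta_\lambda(x'_i,x'_j)>r,$$
at infinite levels $\lambda$. The entries in a condition at level $\lambda$ are required to lie in $G_{\le\lambda}$, and we allow $1$ as an entry. A neighborhood *at level* $\lambda$ uses only this level and consists of tuples in $\Gamma$.

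A neighborhood is a countable union of internal sets. So a limit of tuples outside it can be taken outside it.

**Lemma 4.4.** *Let $H$ be lean. Every neighborhood $U$ over $H$ at level $\lambda$ contains a tuple from $R_H$.*

*Proof:* Let $\bar x\in U$, and add witnesses in $\Gamma$ for the positive formulas. Lemma 3.1 gives $\tilde x$ and $t_j$. Lemma 3.2 gives $t_j'$ with $\|t'_j\|=\|t_j\|$. The tuple $\bar x'=\tilde x(\bar t')$ satisfies the equations, and the upper bounds on norms if $\eta$ is small.

Let $L$ be the convex subgroup generated by $R_Ho$ and the segments of the $t_j'$. For $0\le s\le\|t_j\|$ choose elements $t'_{js}$ and $t_{js}$ that carry $o$ to the points at distance $s$ on the two segments, with the given elements at the ends. By lemma 3.2, an element $p\,t_{js}'^{-1}t'_{js'}\,q$ with $s\ne s'$ and $p,q\in P$ determines all these data, and it is not in $R_H$.

By lemma 1.1 there is therefore a homomorphism $\pi:L\to\Gamma$ that fixes $R_H$ and sends $t'_{js}$ to $t_{js}$. It does not increase norms, and $\pi(\bar x')=\bar x$. Positive formulas and $\delta_\lambda$ are computed inside $L$. So $\bar x'$ satisfies the negated formulas and the lower bounds, and $\bar x'\in U$.

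If $U$ missed $R_H$, we could have chosen the limit $\bar t'$ with $\tilde x(\bar t')\notin U$. □

*Proof of lemma 4.2 in general:* Choose a small skeleton $N\le D$ that contains the parameters. Replace each $\neg\phi$ by $\neg\phi'$, using lemma 4.3. The new condition is satisfiable, has parameters in $N_{\le\mu}$, and is equivalent to $\theta$ on $G_{\le\mu}$.

Repeat the proof for equations with the lean group $H=\langle P,N_{\le\mu}\rangle$. Lemma 4.4 gives a solution in $R_H$. The automorphisms of lemma 1.4 preserve negated positive formulas, since these are absolute for convex subgroups. □

This completes the proof of theorem 4.1.

## §5. Elementary Subgroups

We now solve metric conditions, as well as Diophantine ones, inside a full subgroup. At each level we replace surfaces by Dehn twists, and then show that the resulting words remain valid when their lower level coefficients are changed.

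**Lemma 5.1.** *Let $H$ be lean, let $Y\ni o$ be a surface tree that overlaps no translate of $Ho$, and let $\bar x$ lie in $H^+$. Every neighborhood $U$ of $\bar x$ over $H$ at level $\lambda$ contains a tuple from the convex subgroup generated by $Ho$ and one periodic line.*

*Proof:* Let $S$ be the stabilizer of $Y$. Write $\bar x$ as words in $H$, $S$ and elements $a_1=1,a_2,\dots,a_m$ of $\tilde Y$. Choose the $a_jo$ in distinct orbits, including all those with non-trivial stabilizers. Since $H$ is lean, $Ho$ contains only a small set of orbits of pieces. Let $B\subset H$ be a small set containing the coefficients, the parameters of $U$, and generators for one piece through $o$ from each of these orbits.

Call a homomorphism on $H^+$ that fixes $H$ *faithful* if it preserves all negated positive formulas over $B$ on $S$ and the $a_j$. A limit of the automorphisms of lemma 1.4 gives a faithful $\theta_0$ that sends $S$ and the $a_j$ into $P$.

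The foliation is a limit of weighted two-sided simple closed curves $\gamma$ that bound no Möbius band. This is Thurston's density theorem for orientable surfaces, and follows from [EGPS] for non-orientable ones. Cone points are treated as punctures. The dual trees $Y_\gamma$ converge equivariantly to $Y$. Choose vertices $\xi_j\in Y_\gamma$ that approximate $a_jo$ and are fixed by its stabilizer.

By faithfulness, $\theta_0(\gamma)$ is hyperbolic, and its periodic line is not a translate of a line in $Ho$. Choose $t\in V(\theta_0(\gamma))$ whose norm is the weight of $\gamma$. Assign $t$ to an oriented edge of $Y_\gamma$ stabilized by $\gamma$. Extend equivariantly through $\theta_0$, assigning inverses to reversed edges. Let $w(\xi)$ be the product of these elements along $[\xi_1,\xi]$. Then
$$\theta_\gamma(\sigma)=w(\sigma\xi_1)\theta_0(\sigma),\qquad \theta_\gamma(a_j)=w(\xi_j)\theta_0(a_j)$$
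defines a homomorphism into the convex subgroup generated by $Ho$ and that line. The retraction that kills $V(\theta_0(\gamma))$ turns $\theta_\gamma$ into $\theta_0$. Hence $\theta_\gamma$ is faithful, by theorem 4.1.

The map $\xi\mapsto w(\xi)o$ is an isometric embedding. Indeed, consecutive edges with non-commuting stabilizers give different lines, since $\theta_0$ is injective on $S$. Stabilizers of consecutive edges commute only at the vertex of a disc with two cone points of order 2. There the two assigned elements are equal.

Suppose that no $\theta_\gamma(\bar x)$ lies in $U$. Pass to a faithful limit $\theta$ with $\theta(\bar x)\notin U$. It induces an equivariant isometry of $Y$ onto a surface tree $Y'$, and we define $\theta$ on the remaining orbits according to this isometry.

By proposition 1.3, an element $g$ that preserves $Y'$ conjugates a finite index subgroup of $\theta(S)$ into $\theta(S)$. By faithfulness, some $g_0$ induces the corresponding conjugation in $S$. It preserves $Y$, so $g_0\in S$, and $g=\theta(g_0)$. Thus $\theta(S)$ is the whole stabilizer of $Y'$. The same argument shows that $Y'$ is not a translate of a piece in $Ho$.

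Lemma 1.1, applied in both directions, now shows that $\theta$ is a norm preserving isomorphism between convex subgroups. It preserves $\delta_\lambda$ and Diophantine conditions, so $\theta(\bar x)\in U$, a contradiction. □

**Lemma 5.2.** *Let $N$ be a small skeleton. Let $u_1,\dots,u_m\in P$ be hyperbolic, with periodic lines in distinct orbits, none overlapping a translate of $N_{\le\lambda}o$. Let $\bar x=W(\bar c,\bar v)$ be words over $N_{\le\lambda}$, where $\bar c$ lies in $P$ and includes the $u_j$, and the entries of $\bar v$ lie in the groups $V(u_j)$.*

*Suppose that $\bar c'$ in $P$ satisfies exactly the same positive formulas over $N_{<\lambda}$ as $\bar c$. Let $\bar v'$ correspond to $\bar v$ under the isometries $V(u_j)\to V(u_j')$ that preserve direction. Then $W(\bar c',\bar v')$ lies in every neighborhood of $\bar x$ over $N_{\le\lambda}$ at level $\lambda$.*

*Proof:* The hypotheses on the $u_j$ are negated positive formulas, so they hold for the $u'_j$. Let $H$ be the convex subgroup generated by $P$, $N_{\le\lambda}$ and the $V(u_j)$. Define $H'$ similarly.

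The group $H$ is presented by the multiplication tables of these subgroups and by the following relations. Let $u$ be some $u_j$, or a hyperbolic element of $N_{<\lambda}$. If $p\in P$ and $pup^{-1}=u^{\pm1}$, then $p$ acts with the same sign on $V(u_j)$, respectively on the translations of $E(u)$ in $N_{\le\lambda}$.

To check this by lemma 1.1, it suffices to derive each coincidence $pxq=y$, where $p,q\in P$ and $x,y\notin P$ are generators. For $V(u_j)$ we have $p\in E(u_j)$, and the coincidence is a listed relation. For $N_{\le\lambda}$, (S1) reduces it to $px=xq$. If $p\ne1$, then $x$ is a translation along the line of $p$ times an element of $N_{<\lambda}$, and we use a listed relation.

Consider witnesses in $H$ for a positive formula about $\bar x$, or a pair that realizes some $\delta_\lambda(x_i,x_j)$. Write them as products of generators without cancellation. Their defining equations follow from finitely many relations of the presentation. The part of these relations that concerns $P$ is a positive formula about $\bar c$ over $N_{<\lambda}$. It holds for $\bar c'$, with witnesses in $P$. So the same data exist for $W(\bar c',\bar v')$, with no larger norms. The argument is symmetric, and the lemma follows. □

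**Proposition 5.3.** *Let $D$ be full and let $I$ be a cut. Let $U$ be a neighborhood over $D_I$ of a tuple in $G_I$, with all its levels in $I$. Then $U$ contains a tuple from $D_I$.*

*Proof:* We use induction on the number of levels in the metric conditions. If there are none, this is theorem 4.1. Otherwise let $\lambda$ be the highest one.

Keep fixed the entries that occur in metric conditions, and apply theorem 4.1 to the closed group $\langle D_I,\Gamma\rangle$. This makes the remaining entries words over $D_I$ in a tuple from $\Gamma$. Take that tuple, together with the fixed entries, as the new $\bar x$. Let $N\le D_I$ be a small skeleton containing all the parameters. By lemma 4.3, we may assume that $U$ consists of tuples in $\Gamma$ and is defined over $N_{\le\lambda}$.

Now keep fixed the entries that occur in metric conditions of lower level. Apply lemma 4.4 to $\langle P,N_{\le\lambda}\rangle$, and then lemma 5.1 to each of the finitely many new surfaces that appear. This moves $\bar x$, within $U$, to a tuple $W(\bar c,\bar v)$ as in lemma 5.2. We include the fixed entries among the letters $\bar c$.

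Suppose that $U$ misses $D_I$. By induction, each neighborhood of $\bar c$ over $N_{<\lambda}$ that uses only the lower levels contains a tuple $\bar c'$ from $D_{<\lambda}$. Since $D$ is full, no choice of $\bar v'$ in $\Gamma$, from the line groups of the corresponding $u'_j$, gives $W(\bar c',\bar v')\in U$.

This property is a countable conjunction of internal conditions on $\bar c'$. So it holds for a limit $\bar c'$ in $P$ that satisfies the lower metric conditions and exactly the same positive formulas over $N_{<\lambda}$ as $\bar c$. This contradicts lemma 5.2. □

Starting from a skeleton or an independent pair, apply theorem 2.5 repeatedly. The union of the resulting closed subgroups is full, and we call it the *full hull*.

**Lemma 5.4.** *Let $H,H'$ be groups given by theorem 2.5. An isomorphism $H\to H'$ whose restriction to $G_{\rm fin}$ is induced by an automorphism of $\mathbb A$ extends to the full hulls.*

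*Proof:* By theorem 4.1, the isomorphism preserves hyperbolic elements, conjugacy of line groups, and the existence of flips. If $H$ contains an infinite power of a generator, then the line overlaps the tree of $H$ at that level. So the line group is conjugate to a leaf and lies in $H$. Every other line group meets $H$ in the group generated by its generator and at most one flip. On these line groups, extend by $u^n\mapsto u'^n$. The presentation in theorem 2.5 gives an isomorphism at the next stage, and we continue in the same way. □

**Theorem 5.5.** *Every full subgroup is an elementary substructure of $G$.*

*Proof:* By induction on formulas, suppose that $\psi(z,\bar d)$ is absolute for all full subgroups. Let $D$ be full, let $\bar d$ lie in $D$, and suppose that $\psi(z,\bar d)$ holds in $G$ but has no solution in $D$. Take a small admissible $M$ containing $z$ and $\bar d$, and put $N=G\cap M$.

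By proposition 5.3, a limit of tuples from $D$ gives an embedding $s:N\to G$ with the following properties.

- It fixes $\bar d$ and $N\cap G_{\rm fin}$.
- It preserves positive formulas and their negations.
- At every infinite level of $N$ it preserves norms and does not decrease $\delta_\lambda$.
- The formula $\psi(s(z),\bar d)$ fails in $G$.

We check that $s(N)$ is a skeleton. The map $s$ preserves levels, and (C1), (S1) and (S4) follow at once. A finite set of infinite level is centered exactly when one of its elements, or a product of two, is hyperbolic in $X$. This can be read from norms, which gives (S2).

For (S3), let $u\in N$ be a centered generator of infinite level. By (S4), $s(u)$ is not a standard proper power. If it were an infinite power, its segment would be periodic. Then (S1) would give a shorter non-trivial translation along its axis in $s(N)$, and hence along the axis of $u$ in $N$. This is impossible.

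On the translations of a line leaf, $s$ is an isomorphism between pure subgroups of ${}^*\mathbb Z$ that fixes $1$. It is therefore elementary, and extends to an isomorphism of the whole line groups. By theorem 2.5 and lemma 5.4, $s$ extends to an isomorphism of the full hulls of $N$ and $s(N)$ that fixes $G_{\rm fin}$. Since $\psi$ is absolute for both, $\psi(s(z),\bar d)$ holds, a contradiction. □

**Theorem 5.6.** *If $\mathbb A$ is a finite acylindrical graph of groups and $\mathbb A'\equiv\mathbb A$, then $\pi_1(\mathbb A')\equiv\pi_1(\mathbb A)$.*

*Proof:* For a given $\kappa$, acylindricity is a first order property of $\mathbb A$. Put both graphs of groups in $\mathfrak M$. Their interpretations are special and elementarily equivalent, hence isomorphic. So the closed subgroups $G_{\rm fin}$ and $G'_{\rm fin}$ are isomorphic. The proof of lemma 5.4 extends this isomorphism to their full hulls, which are elementary by theorem 5.5. □

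## §6. NIP and Stability

By theorems 2.5 and 5.5, the type of an independent pair is determined by its two halves and by their joint types in $\mathbb A$ and ${}^*\mathbb Z$. We obtain independent pairs from indiscernible sequences. Indiscernibility always refers to the structure $\mathfrak M$.

**Theorem 6.1.** *Let $A$ and $B$ be NIP groups. Then $A*B$ is NIP.*

The disjoint union of two NIP structures is NIP, so this is a special case of the following theorem.

**Theorem 6.2.** *Let $\mathbb A$ be a finite acylindrical graph of groups. Then $\pi_1(\mathbb A)$ is NIP if and only if $\mathbb A$ is NIP, and it is stable if and only if $\mathbb A$ is stable.*

We first verify (I2) for a base that contains both ends of an indiscernible sequence.

**Lemma 6.3.** *Let $M_0$ be admissible, and let $(c_j)_{j\in\mathbb Q}$ be tuples with $c_j\in M_0$ for $|j|>1$. Suppose that for each finite subset of $M_0$ there is $\rho>1$ such that $(c_j)_{|j|<\rho}$ is indiscernible over it. If $M_2$ is generated by $M_0$ and one $c_j$ with $|j|<1$, then (I2) holds.*

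*Proof:* Call an index *inner* if $|j|<1$. Let $z$ be a vertex definable over $M_0$ and finitely many inner terms. We claim that there is $b_\infty\in N_0$ such that $d(b_\infty o,z)\lesssim\nu$ whenever $\nu\in M_0$ and $d(bo,z)\le\nu$ for some $b\in N_0$.

Moving the inner indices to consecutive blocks gives an indiscernible sequence $(z_\tau)$ through $z$. By the ultrametric inequality for levels, the level of $d(z_\tau,z_{\tau'})$, for $\tau<\tau'$, is independent of $\tau'$ or independent of $\tau$. Say the former. If $d(bo,z)\le\nu$, the same holds for an inner block $\tau'$ to the right of that of $z$. So $d(z,z_{\tau'})\lesssim\nu$. This then holds for a fixed block in $(1,\rho)$, whose vertex lies in $M_0$. That proves the claim.

Suppose that $AxN_0$ has no least level, and that we are not in the exceptional case. When $A=K\cap N_2$, always choose the left factor to minimize the length, and note that $x\notin KN_0$. For each $axb$, of length $\nu$, there is a product $a'xb'$ of lower level.

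If $|b^{-1}b'|\gg\nu$, then at that level $axb$ carries an arc of $N_0$ to an arc of $A$. By (1) in the proof of theorem 2.5, this is one of the excluded cases. Therefore $b^{-1}b'$ has level $\nu$, or $A=N_0$ and $a'a^{-1}$ has level $\nu$. In either case this level is represented in $M_0$.

Let $x_1=x,x_2,x_3$ be obtained by putting three different inner terms in the definition of $x$. When $A=K\cap N_2$, obtain $u_1,u_2$ from the generator of $K$ in the same way. Put
$$F=\{x_1^{-1}x_2,\ x_1^{-1}x_3\}\ \text{ if }A=N_0,\qquad F=\{x_1^{-1}u_1x_1,\ x_2^{-1}u_2x_2\}\ \text{ if }A=K\cap N_2.$$
By indiscernibility, $F$ moves $bo$ by $\lesssim\nu$.

Suppose that $F$ centralizes a hyperbolic element. By indiscernibility, either $x\in N_0$, or the centralizer is the same for all choices of indices and is thus defined over $M_0$. The latter gives $x\in N_0K'N_0$ in the first case and $x\in KN_0$ in the second. These cases are excluded.

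So $F$ fixes no arc at any level above $\nu$. Hence $bo$ is at distance $\lesssim\nu$ from a definable vertex $z$ of least displacement under $F$. If $A=1$, the same holds with $z=x^{-1}o$.

The claim now gives $b_\infty\in N_0$ with $|b^{-1}b_\infty|\lesssim\nu$ for all our products $axb$. If $A=N_0$, the symmetric argument gives $a_\infty$. Otherwise take the best left factor for $b_\infty$. Then $a_\infty xb_\infty$ has least level, a contradiction. □

*Proof of theorem 6.2:* The structure $\mathbb A$ is definable in $\pi_1(\mathbb A)$, which gives the "only if" assertions. Fix a small admissible model, over which all the sequences below are taken to be indiscernible.

Suppose that $\mathbb A$ is NIP, and that $\phi(x,y)$ has the independence property in $G$. By Ramsey's theorem and saturation, there are a tuple $p$ and an indiscernible sequence $(q_{j,\epsilon})$, indexed lexicographically by $\mathbb Q\times\{0,1\}$, with two properties. The pairs $(q_{j,0},q_{j,1})$ are indiscernible over $p$, and
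$$G\models\phi(p,q_{j,0})\wedge\neg\phi(p,q_{j,1})\quad\text{for all }j.$$
Let $M_0$ be generated by the fixed model and the $q_{j,\epsilon}$ with $|j|>1$. Let $M_1$, $M_2$ and $M_2'$ be generated over $M_0$ by $p$, $q_{0,0}$ and $q_{0,1}$ respectively. There is an elementary isomorphism $\sigma:M_2\to M_2'$ over $M_0$ that sends $q_{0,0}$ to $q_{0,1}$.

Both $(N_1,N_2)$ and $(N_1,N_2')$ are independent over $N_0$. For (I1), replace the index $0$ by an index slightly larger than $1$. Property (I2) is lemma 6.3.

We claim that $\mathrm{id}_{M_1}\cup\sigma$ is a partial elementary map of $\mathbb A$, and also of $({}^*\mathbb Z,+,1)$. In either structure, take a tuple $a$ from $M_1$ and a tuple $f(q_{0,0})$ from $M_2$, where $f$ is definable over $M_0$. For some $\rho>1$, the sequence $f(q_{j,\epsilon})$ with $|j|<\rho$ is indiscernible, and its pairs are indiscernible over $a$. So the truth value of a formula $\psi(a,f(q_{j,\epsilon}))$ depends only on $\epsilon$. By NIP it cannot alternate infinitely often, so it does not depend on $\epsilon$ either. This proves the claim.

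Extend the two partial maps to automorphisms of $\mathbb A$ and of $({}^*\mathbb Z,+,1)$. The first induces an automorphism of $G_{\rm fin}$. The second induces an automorphism of each line leaf attached to $N_0$, fixing its chosen flip. On a leaf attached only to $N_1$, take the identity. On a leaf attached only to $N_2$, take the restriction of an automorphism of $\mathfrak M$ that extends $\sigma$.

These maps agree with the identity on $N_1$, and with $\sigma$ on $N_2$, along all the identifications in theorem 2.5. They therefore define an isomorphism between the groups associated with the two pairs. By lemma 5.4 it extends to the full hulls. It preserves every relation symbol, fixes $p$, and sends $q_{0,0}$ to $q_{0,1}$. Both hulls are elementary by theorem 5.5. Hence $\phi(p,q_{0,0})$ and $\phi(p,q_{0,1})$ have the same truth value, a contradiction.

Now suppose that $\mathbb A$ is stable and $G$ is not. There is an indiscernible sequence $c_j=(p_j,q_j)$, $j\in\mathbb Q$, such that $\phi(p_i,q_j)$ holds exactly when $i<j$. Let $M_0$ be generated by the fixed model and the $c_j$ with $|j|>1$. Let $M_1$, $M_2$ and $M_2'$ be generated over it by $c_0$, $c_{-1/2}$ and $c_{1/2}$.

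Both pairs are again independent, with the copies for (I1) taken from the end on the appropriate side. Indiscernible sequences in the stable structures $\mathbb A$ and $({}^*\mathbb Z,+,1)$ are indiscernible sets. So $\mathrm{id}_{M_1}\cup\sigma$ is again elementary in both structures. The same isomorphism of full hulls shows that $\phi(p_0,q_{-1/2})$ and $\phi(p_0,q_{1/2})$ have the same truth value, a contradiction. □
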